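\documentclass[11pt, a4paper]{article}

\usepackage[UKenglish]{babel}
\usepackage{a4wide}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\E{\mathbb{E}}
\def\emm{\mathrm{e}}
\def\calG{\mathcal{G}}
\def\calF{\mathcal{F}}
\def\calS{\mathcal{S}}
\def\calE{\mathcal{E}}

\title{Which graphs have fast extinction?\\ Polymers and the contact process with unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The contact process is the standard model of a recurrent infection on a graph. When the degrees are bounded, it dies out quickly at every sufficiently small infection rate. Without a degree bound this can fail, because stars and dense subgraphs hold the infection for a long time and reinfect one another from far away. The existence of a subcritical phase has been decided for several random graph models, but on general graphs the known sufficient conditions for fast extinction and for long survival are far apart.

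We give a condition that is both necessary and sufficient. On every graph, the mean extinction time is polynomially equivalent to the generating function of subtrees, up to a polynomial change in the infection rate. Consequently, a class of finite graphs has polynomial extinction time at some positive rate if and only if its $n$-vertex members have at most $K^k n^K$ subtrees with $k$ edges, for some constant~$K$. For planar graphs, and for any class of bounded degeneracy, the condition is that every connected set $S$ has total degree $O(|S|+\log n)$. The main step is a survival bound for an arbitrary connected set, which builds on the edge perspective on polymer models of Galanis, Goldberg and Stewart.
\end{abstract}

\section{Introduction}

The contact process~\cite{harris, liggett} describes an infection that spreads along the edges of a graph and confers no immunity. The first question to ask about it is whether it has a subcritical phase, that is, whether the infection disappears quickly once the infection rate is small enough. For graphs of bounded degree, a comparison with a branching process shows that it does. The aim of this paper is to answer the question for all graphs.

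To fix notation, let $G=(V,E)$ be a locally finite simple graph and let $\lambda>0$. Each vertex carries a Poisson process of \emph{recovery marks} of rate~$1$, and each ordered pair of adjacent vertices carries a Poisson process of \emph{arrows} of rate~$\lambda$, all independently. An infection path moves forwards in time, avoids recovery marks, and may follow finitely many arrows. If $A$ is the set infected at time~$0$, then the vertices infected at time $t$ are those reached by an infection path from $A\times\{0\}$. The \emph{extinction time} $\tau_A$ is the supremum of the times reached by such paths, and we write $\tau_v$ for $\tau_{\{v\}}$. It is increasing in $A$, in $\lambda$ and in the graph, and $\tau_A=\max_{v\in A}\tau_v$ for finite~$A$.

Ganesh, Massouli\'e and Towsley~\cite{gmt} studied which features of a finite graph govern $\tau_V$. They showed that a small spectral radius forces fast extinction and that strong edge expansion forces long survival. Neither condition is necessary. The key local obstruction is that a star with $d$ leaves retains the infection for time $\exp(\Omega(\lambda^2d))$ when $d$ is large~\cite{pemantle, bbcs}, and this removes the subcritical phase from random graphs with power-law degrees~\cite{bbcs, cd}. An exact answer is known for Galton--Watson trees and the corresponding configuration models, where a subcritical phase exists precisely when the degrees have an exponential tail~\cite{hd, bnns}. For general graphs, M\'enard and Singh~\cite{ms} gave a sufficient condition for extinction in terms of cumulative merging, and applied it to random geometric graphs. Jahnel, L\"uchtrath and M\"onch gave a sufficient condition for one-dimensional random graphs~\cite{jlm1}, and showed that a vanishing percolation threshold rules out a subcritical phase~\cite{jlm2}. Komj\'athy, Seiler and Valesin~\cite{ksv} studied how communities prolong survival in random intersection graphs. The survival bounds of~\cite{mmvy, sv} hold on all connected graphs, but they require $\lambda$ to exceed the critical value of~$\mathbb{Z}$.

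To our knowledge, no necessary and sufficient condition has been given for arbitrary graphs. The difficulty, explained in~\cite{ms}, is that local obstructions cooperate. Two stars that can reinfect each other behave like one larger star, which can then cooperate with stars further away, and so on through an unbounded number of scales. Dense subgraphs take part as well, and their effect is not determined by the stars they contain.

\subsection{Main Results}

Galanis, Goldberg and Stewart~\cite{ggs} removed the bounded-degree assumption from polymer-model algorithms by measuring a connected set through its edges, in place of its vertices. Measured in this way, connected sets can be counted at an exponential rate that does not depend on the graph. We apply this idea to the contact process. We show that the edges of any connected set contribute \emph{additively} to the logarithm of the survival time, at a fixed cost per vertex, however they are arranged. Counting connected sets then turns this into a bound in terms of the following quantity.

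\begin{definition}
A \emph{subtree} of $G$ is a finite subgraph that is a tree; it need not be induced. For $v\in V$ and $z>0$, let $Z_v(z)=\sum_{T\ni v}z^{|E(T)|}\in[1,\infty]$, where the sum is over the subtrees that contain~$v$.
\end{definition}

\begin{restatable}{theorem}{mainthm}\label{thm:main}
There is an absolute constant $C$ such that, for every locally finite graph $G$, every vertex $v$ and every $\lambda\in(0,\frac12]$,
\[
\big(\tfrac12 Z_v(\lambda^C)\big)^{1/C}\;\le\;\E\tau_v\;\le\;Z_v(\lambda).
\]
\end{restatable}

The upper bound is the easy half. On trees it is essentially the recursion of Bhamidi, Nam, Nguyen and Sly~\cite{bnns}, and we include a short proof for general graphs. Our contribution is the lower bound, and with it the characterisations below.

For a finite set $S\subseteq V$, let $\partial S$ be the set of vertices outside $S$ with a neighbour in~$S$, and let $\deg(S)=\sum_{u\in S}\deg_G(u)$ be the total degree of~$S$. For $u\in S$, let $d_S(u)$ be the number of neighbours of $u$ in~$S$, or $1$ if there are none.\footnote{All logarithms are natural, and all connected sets are finite and non-empty.}

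\begin{corollary}\label{cor:finite}
Let $\calG$ be a class of finite graphs with at least two vertices. The following are equivalent, where $G=(V,E)$ ranges over $\calG$ and $n=|V|$.
\begin{enumerate}[label=(\roman*)]
\item There are $\lambda>0$ and $K$ such that $\E\tau_V\le n^K$.
\item There is $K$ such that, for every $k$, $G$ has at most $K^kn^K$ subtrees with $k$ edges.
\item There is $K$ such that $|\partial S|+\sum_{u\in S}\log d_S(u)\le K(|S|+\log n)$ for every connected set~$S$.
\end{enumerate}
If $\calG$ has bounded degeneracy,\footnote{That is, there is $\kappa$ such that every subgraph of a member of $\calG$ has a vertex of degree at most~$\kappa$.} then they are also equivalent to the following.
\begin{enumerate}[label=(\roman*), start=4]
\item There is $K$ such that $\deg(S)\le K(|S|+\log n)$ for every connected set~$S$.
\end{enumerate}
If (i)--(iii) fail, then $\calG$ contains a sequence of graphs along which $\Pr(\tau_V\le n^K)\to0$ for every fixed $\lambda>0$ and~$K$.
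\end{corollary}

\begin{corollary}\label{cor:infinite}
Let $v$ be a vertex of an infinite, connected, locally finite graph. Let $a_k$ be the number of $k$-edge subtrees containing~$v$, let $\gamma=\limsup_k a_k^{1/k}$, and let $\lambda_*=\sup\{\lambda\ge0:\E\tau_v<\infty\}$. Then
\[
\lambda_*\ge\gamma^{-1}\qquad\text{and}\qquad\min\{\lambda_*,\tfrac12\}\le\gamma^{-1/C}.
\]
In particular, $\lambda_*>0$ if and only if $\gamma<\infty$. This holds if and only if $|\partial S|+\sum_{u\in S}\log d_S(u)=O(|S|)$ over the connected sets $S\ni v$.
\end{corollary}

\begin{remark}
Throughout, a subcritical phase means polynomial extinction time on finite graphs, and finite mean extinction time on infinite graphs. We make no claim about almost sure extinction when the mean is infinite. We have not optimised the constant~$C$.
\end{remark}

\section{Polymers}\label{sec:polymers}

Our polymers are the connected sets $S\subseteq V$, and we write $\bar S=S\cup\partial S$. The size of a polymer in~\cite{ggs} is its total degree. For the contact process, the edges leaving $S$ and the edges inside $S$ have different effects, so we use the following refinement.

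\begin{definition}
The \emph{mass} of a polymer $S$ is $M(S)=\lambda^2|\partial S|+\sum_{u\in S}\log d_S(u)$.
\end{definition}

The next example shows that neither the boundary nor the total degree would do on its own.

\begin{example}
Arrange the cliques $K_2,K_3,\ldots$ in a row, join $K_j$ to $K_{j+1}$ by a path of length~$s_j$, and take $v$ in the first clique. If $s_j=j$, then $|\partial S|=O(|S|)$ for all polymers $S\ni v$, but Corollary~\ref{cor:infinite} gives $\lambda_*=0$. If $s_j=\lceil j^{3/2}\rceil$, then $\deg(S)/|S|$ is unbounded, but Corollary~\ref{cor:infinite} gives $\lambda_*>0$.
\end{example}

We first record how to sum over polymers without a degree bound. The lemma plays the role of the count by total degree in~\cite{ggs}, and its proof is the classical percolation bound for lattice animals~\cite{kesten}.

\begin{lemma}\label{lem:count}
Let $\calS$ be a family of polymers containing~$v$, let $z>0$ and let $\theta\in(0,1)$. Then
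\[
\sum_{T:\,V(T)\in\calS}z^{|E(T)|}\;\le\;\sup_{S\in\calS}\;(z/\theta)^{|S|-1}(1-\theta)^{-|\partial S|}\prod_{u\in S}d_S(u).
\]
\end{lemma}
\begin{proof}
A spanning tree of $G[S]$ is determined by the parent of each vertex other than~$v$, so there are at most $\prod_{u\in S}d_S(u)$ of them. Now keep $v$, and keep every other vertex independently with probability~$\theta$. The component of $v$ equals $S$ with probability $\theta^{|S|-1}(1-\theta)^{|\partial S|}$, so these numbers sum to at most~$1$.
\end{proof}

The upper bound in Theorem~\ref{thm:main} comes from a reversible chain that adds and removes one edge at a time. We prove it in Section~\ref{sec:dynamics}.

\begin{restatable}{lemma}{upperlem}\label{lem:upper}
For every locally finite graph, every vertex $v$ and every $\lambda>0$, we have $\E\tau_v\le Z_v(\lambda)$.
\end{restatable}

For the lower bound, we distribute the mass of a polymer over edges. Certain vertices will store the infection in sets of their neighbours, and these sets may overlap.

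\begin{definition}\label{def:reservoir}
A \emph{reservoir system} for a polymer $S$ consists of a set $H\subseteq S$ of \emph{hubs} and, for each hub~$v$, an integer \emph{level} $\ell_v\ge1$ and a \emph{reservoir} $L_v\subseteq V\setminus H$ of neighbours of~$v$. We require that each $x\in L_v$ lies in at most $\ell_v$ reservoirs, all of level~$\ell_v$. Let
\[
m(\ell)=64\lceil\ell^{1/8}\rceil,\qquad r(\ell)=\min\Big\{\frac{\lambda^2}{m(\ell)^2},\ \frac{\log m(\ell)}{\ell}\Big\},\qquad g_v=r(\ell_v)\,|L_v|.
\]
\end{definition}

Thus each edge between a hub and its reservoir has weight $r(\ell)$, and $g_v$ is the total weight at~$v$. Informally, we will cut time into slots of length $1/m$. An edge carries the infection out and back in two consecutive slots with probability of order $\lambda^2/m^2$. A reservoir vertex recovers in a given slot with probability about $\emm^{-\log m}$, and this saving has to be shared between $\ell$ edges.

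The following lemma is the core of the paper. It makes no assumption about where the hubs lie in~$S$.

\begin{restatable}{lemma}{reservoirlem}\label{lem:reservoir}
There are absolute constants $c_0,C_0>0$ such that, for every $\lambda\in(0,\frac12]$, every reservoir system for a polymer~$S$ and every integer $t\ge1$,
\[
\Pr(\tau_{\bar S}\le t)\;\le\;t\,\lambda^{-C_0|S|}\prod_{v\in H}\ell_v^{C_0}\emm^{-c_0g_v}.
\]
\end{restatable}

We prove Lemma~\ref{lem:reservoir} in Section~\ref{sec:details}. As in the counting argument of~\cite{ggs}, we remove large degrees by stringing the children of each vertex of a spanning tree along a path. This gives a comparison with an inhomogeneous process on a line. We analyse that process in Section~\ref{sec:line} by a recursion that treats all scales at once.

\section{Application to arbitrary graphs}

We now deduce the main results from the lemmas of Section~\ref{sec:polymers}. From here on, we use the Chernoff bound in the following form: a sum of independent indicators with mean at least $\mu$ is smaller than $\mu/2$ with probability at most~$\emm^{-\mu/8}$.

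\subsection{Survival on a polymer}

\begin{theorem}\label{thm:survival}
There are absolute constants $c_1,C_1>0$ such that, for every $\lambda\in(0,\frac12]$, every polymer $S$ and every integer $t\ge1$,
\[
\Pr(\tau_{\bar S}\le t)\;\le\;t\,\lambda^{-C_1|S|}\emm^{-c_1M(S)}.
\]
\end{theorem}
\begin{proof}
We construct one reservoir system for each of the two terms in $M(S)$. The theorem follows by taking the geometric mean of the two bounds from Lemma~\ref{lem:reservoir}.

\textbf{The boundary.} Make every vertex of $S$ a hub of level~$1$, and place each vertex of $\partial S$ in the reservoir of one of its neighbours in~$S$. Then $\sum_vg_v=\lambda^2|\partial S|/64^2$ and $\prod_v\ell_v=1$.

\textbf{The internal degrees.} Let $\ell_0=\lceil\lambda^{-40}\rceil$ and $\ell_{j+1}=\ell_j^2$. For $\ell\ge\ell_0$ and $m=m(\ell)$, we have
\[
m^2\log m\le m^3\le2^{21}\ell^{3/8}\le\lambda^2\ell,
\]
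so $\ell\,r(\ell)=\log m\ge\frac18\log\ell$. Say that $u\in S$ has \emph{class} $j\ge0$ if $\ell_j^2\le d_S(u)<\ell_j^4$. Every $u$ with $d_S(u)\ge\ell_0^2$ has exactly one class.

Independently for each vertex of~$S$, make it a hub of level $\ell_j$ with probability $2/\ell_j$, for $j\ge0$, and otherwise a non-hub. This is possible since $\sum_j2/\ell_j\le\frac12$. Call a vertex of class $j$ \emph{good} if it is a non-hub and is adjacent to at least $\ell_j$ hubs of level~$\ell_j$. The expected number of such adjacent hubs is at least $2\ell_j$, so the vertex is good with probability at least~$\frac14$. Place each good vertex of class $j$ in the reservoirs of exactly $\ell_j$ of these hubs. The result is a reservoir system.

A good vertex $u$ of class $j$ contributes $\ell_jr(\ell_j)\ge\frac1{32}\log d_S(u)$ to $\sum_vg_v$. Hence
\[
\E\sum_{v\in H}g_v\ge\frac1{128}\Big(\sum_{u\in S}\log d_S(u)-2|S|\log\ell_0\Big),
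\qquad
\E\sum_{v\in H}\log\ell_v=|S|\sum_{j\ge0}\frac{2\log\ell_j}{\ell_j}\le|S|.
\]
Since $\log\ell_0=O(\log\frac1\lambda)$, some outcome satisfies
\[
\sum_{v\in H}(c_0g_v-C_0\log\ell_v)\ge\frac{c_0}{128}\sum_{u\in S}\log d_S(u)-O\big(|S|\log\tfrac1\lambda\big).\qedhere
\]
\end{proof}

Next we pass to a single initially infected vertex.

\begin{lemma}\label{lem:single}
There is an absolute constant $C_2$ such that $\emm^{2M(S)}\le\lambda^{-C_2|S|}(\E\tau_v)^{C_2}$ for every $\lambda\in(0,\frac12]$ and every polymer $S\ni v$.
\end{lemma}
\begin{proof}
By monotonicity, we may assume that $G=G[\bar S]$. Let $X=\lambda^{C_1|S|}\emm^{c_1M(S)}$. We have $\E\tau_{\bar S}\ge X/8$. For $X\ge2$ this follows from Theorem~\ref{thm:survival} with $t=\lfloor X/2\rfloor$, and otherwise it holds because $\E\tau_{\bar S}\ge1$.

Every $u\in\bar S$ is joined to $v$ by a path of length at most~$|S|$. The infection travels along this path with probability at least $(\lambda/(1+\lambda))^{|S|}\ge\lambda^{2|S|}$. By the strong Markov property, $\E\tau_v\ge\lambda^{2|S|}\E\tau_u$. Since $\tau_{\bar S}\le\sum_{u\in\bar S}\tau_u$, we obtain
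\[
\E\tau_v\ge\frac{\lambda^{2|S|}X}{8|\bar S|}.
\]
Finally, $8|\bar S|\le8|S|+8M(S)/\lambda^2\le\lambda^{-O(|S|)}\emm^{c_1M(S)/2}$. Rearranging, and using $\E\tau_v\ge1$, gives the lemma.
\end{proof}

\subsection{Proofs of the main results}

\mainthm*
\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, let $C=2C_2+2$. Apply Lemma~\ref{lem:count} with $z=\lambda^C$ and $\theta=\lambda^2$ to the polymers $S\ni v$ with $|S|\ge2$. We have $(1-\theta)^{-1}\le\emm^{2\theta}$ and $|S|\le2(|S|-1)$, so Lemma~\ref{lem:single} gives
\[
Z_v(\lambda^C)-1\le\sup_S\lambda^{2C_2(|S|-1)}\emm^{2M(S)}\le(\E\tau_v)^{C_2}.
\]
Since $\E\tau_v\ge1$, it follows that $Z_v(\lambda^C)\le2(\E\tau_v)^C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Suppose that (iii) holds. By Lemma~\ref{lem:count} with $z=1$ and $\theta=\frac12$, each vertex lies in at most $2^k\emm^{K(k+1)}n^K$ subtrees with $k$ edges, which gives~(ii). If (ii) holds and $\lambda=1/(2K)$, then Lemma~\ref{lem:upper} gives $\E\tau_V\le\sum_vZ_v(\lambda)\le2n^{K+1}$, which is~(i).

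If (iii) fails, choose graphs $G_j\in\calG$ and polymers $S_j$ that violate it with $K=j$. The number $n_j$ of vertices of $G_j$ tends to infinity. For fixed $\lambda\le\frac12$ we have $M(S_j)\ge\lambda^2j(|S_j|+\log n_j)$. So, for large~$j$, Theorem~\ref{thm:survival} gives $\Pr(\tau_V\le t)\le t\,n_j^{-c_1\lambda^2j}$ for all integers $t\ge1$. Larger $\lambda$ are covered by monotonicity. This proves the last assertion, and shows that (i) fails.

Finally, $|\partial S|+\sum_{u\in S}\log d_S(u)\le\deg(S)$ in every graph. If the degeneracy is at most~$\kappa$, then also $\deg(S)\le2|E(G[\bar S])|\le2\kappa(|S|+|\partial S|)$. So (iii) and (iv) are equivalent in that case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
The series $Z_v$ has radius of convergence $1/\gamma$, so both inequalities follow from Lemma~\ref{lem:upper} and Theorem~\ref{thm:main}. If $(|\partial S|+\sum_{u\in S}\log d_S(u))/|S|$ is bounded, then $\gamma<\infty$ by Lemma~\ref{lem:count}. If it is unbounded, then so is $M(S)/|S|$, and Lemma~\ref{lem:single} gives $\E\tau_v=\infty$ for every $\lambda\in(0,\frac12]$.
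\end{proof}

\section{Details of the two comparison processes}

\subsection{Polymer dynamics}\label{sec:dynamics}

The chain below is in the spirit of the polymer dynamics of~\cite{chen, ggs}. Its rule for postponing recoveries is adapted from~\cite{bnns}.

\upperlem*
\begin{proof}
By monotone convergence, we may assume that $G$ is finite. Define a chain whose states are $\emptyset$ and the subtrees containing~$v$, starting from~$\{v\}$. In state~$T$, an arrow from $x\in T$ to $y\notin T$ adds the vertex $y$ and the edge~$xy$. A recovery mark at a leaf $y\ne v$ of $T$ removes~$y$. A recovery mark at $v$ moves the chain from $\{v\}$ to $\emptyset$. All other marks are ignored, and the chain moves from $\emptyset$ to $\{v\}$ at rate~$1$.

Until the chain first reaches $\emptyset$, it contains every infected vertex. Hence $\tau_v$ is at most the hitting time $\tau'$ of~$\emptyset$. The chain is irreducible, and it satisfies detailed balance for the weights $\lambda^{|E(T)|}$, with weight $1$ on~$\emptyset$. The stationary probability of $\emptyset$ is therefore $1/(1+Z_v(\lambda))$. By the renewal theorem it also equals $1/(1+\E\tau')$.
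\end{proof}

\subsection{A process on a line}\label{sec:line}

Let $N\ge2$, let $p\in(0,\frac12]$, and let $q_1,\ldots,q_N\in(0,1-p]$. The \emph{line process} $\eta_t\subseteq[N]$ evolves in discrete time as follows, with all choices independent.
\begin{enumerate}
\item Each $i\in\eta_t$ occupies each of its neighbours $i\pm1$ in $[N]$ with probability~$p$. Together with $\eta_t$, the newly occupied sites form the set $\eta_t'$.
\item Each site $i$ is emptied with probability~$q_i$. What remains of $\eta_t'$ is $\eta_{t+1}$.
\end{enumerate}
We need the following theorem of van den Berg, H\"aggstr\"om and Kahn, which they used to prove a conjecture of Konno.

\begin{lemma}[{\cite[Theorem 4]{bhk}}]\label{lem:bhk}
Consider independent bond percolation, with arbitrary edge probabilities, on a finite planar directed graph. Suppose that a face is bounded by a cycle (ignoring directions) whose vertices form four consecutive arcs $U,A,W,B$. Conditioned on the event $U\to W$ that an open directed path leads from $U$ to~$W$, the indicators of the events $U\to a$, for $a\in A$, and $U\not\to b$, for $b\in B$, are positively associated.
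\end{lemma}

\begin{lemma}\label{lem:konno}
Let $\eta_0=[N]$, let $t\ge1$ and $j\in[N]$, and let $I^-\subseteq[1,j)$ and $I^+\subseteq(j,N]$. Conditioned on $j\in\eta_t$, the events $\eta_t\cap I^-=\emptyset$ and $\eta_t\cap I^+=\emptyset$ have non-positive correlation.
\end{lemma}
\begin{proof}
We may assume that $I^-$ and $I^+$ are non-empty. Represent each step by three layers of upward edges in the grid $[N]\times\{0,\ldots,3t\}$. The first layer has open vertical edges, and diagonals from $i$ to $i+1$ that are open with probability~$p$. The second is the same, with diagonals from $i$ to $i-1$. The third has only vertical edges, open with probabilities $1-q_i$. A move to the right followed by a move to the left reaches nothing new, so $\eta_t$ has the law of the set of sites in the top row that are reachable from the bottom row.

Add horizontal edges of probability~$0$ along the top and bottom rows. The graph is planar and its outer face is bounded by a cycle. Apply Lemma~\ref{lem:bhk} with $U$ the bottom row and $W=\{(j,3t)\}$. The first event is decreasing in the associated indicators and the second is increasing.
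\end{proof}

The next lemma shows that the sites contribute multiplicatively, even when most of the line is subcritical. The convolution in its proof is that of Holley and Liggett~\cite{hl}. Liggett~\cite{liggett92} used their method to obtain survival criteria of product form for inhomogeneous contact processes on~$\mathbb{Z}$.

\begin{lemma}\label{lem:line}
If $\eta_0=[N]$, then $\Pr(\eta_t=\emptyset)\le t\,p^{-7N}\prod_{i=1}^Nq_i$ for every $t\ge1$.
\end{lemma}
\begin{proof}
Since the process is monotone and starts from $[N]$, the set $\eta_t$ is stochastically decreasing in~$t$. Let $\rho_t(j)=\Pr(j\in\eta_t)$ for $j\in[N]$, and let $\rho_t(N+1)=1$. For $0\le k<l\le N+1$, let $J$ be the set of integers strictly between $k$ and~$l$, and define
\begin{align*}
F_t^-(k,l)&=\Pr(\eta_t\cap J=\emptyset,\ k\in\eta_t),&
F_t^+(k,l)&=\Pr(\eta_t\cap J=\emptyset,\ l\in\eta_t),\\
Y_t(k,l)&=\Pr(\eta_t'\cap J\ne\emptyset,\ \eta_{t+1}\cap J=\emptyset),&
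W(k,l)&=\mathrm{Cat}_{|J|}\;p^{-2(|J|+1)}\prod_{j\in J}\frac{q_j}{p^2}.
\end{align*}
Here $\mathrm{Cat}_s\le4^s$ is the $s$th Catalan number. For $J\ne\emptyset$, the Catalan recurrence gives
\begin{equation}\label{eq:catalan}
W(k,l)=\sum_{j\in J}\frac{q_j}{p^2}\,W(k,j)\,W(j,l).
\end{equation}
We prove by induction on $|J|$ that, for all $t\ge0$,
\begin{equation}\label{eq:claim}
F_t^\pm(k,l)\le W(k,l)\,\rho_t(l).
\end{equation}
If $J=\emptyset$, then $W(k,l)=p^{-2}$. The only case that is not immediate is that of $F_t^-$ with $k,l\in[N]$, and there $\rho_t(l)\ge\rho_{t+1}(l)\ge p(1-q_l)\rho_t(k)\ge p^2\rho_t(k)$.

Suppose that $J\ne\emptyset$. The probability that $J$ is empty does not decrease from time $t$ to time $t+1$. It falls by at least $pF_t^\pm(k,l)$ in the first half of the step, and rises by $Y_t(k,l)$ in the second half. Hence $pF_t^\pm(k,l)\le Y_t(k,l)$.

On the event defining $Y_t(k,l)$, some $j\in\eta_t'\cap J$ is emptied and $\eta_{t+1}$ misses $J\setminus\{j\}$. Reversing the outcome at $j$, and then using Lemma~\ref{lem:konno}, gives
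\[
Y_t(k,l)\le\sum_{j\in J}\frac{q_j}{1-q_j}\Pr(\eta_{t+1}\cap J=\{j\})
\le\sum_{j\in J}\frac{q_j}{p}\cdot\frac{F^+_{t+1}(k,j)\,F^-_{t+1}(j,l)}{\rho_{t+1}(j)}.
\]
By the induction hypothesis and~\eqref{eq:catalan},
\begin{equation}\label{eq:flux}
Y_t(k,l)\le p\,W(k,l)\,\rho_{t+1}(l)\le p\,W(k,l)\,\rho_t(l),
\end{equation}
which proves~\eqref{eq:claim}.

Finally, $Y_t(0,N+1)$ is the probability that the process dies out exactly at time $t+1$. By~\eqref{eq:flux}, it is at most $4^Np^{-4N-1}\prod_iq_i\le p^{-7N}\prod_iq_i$.
\end{proof}

\section{Details of the survival bound for reservoir systems}\label{sec:details}

Fix $\lambda\in(0,\frac12]$, a polymer $S$ and a reservoir system for~$S$. By monotonicity, we may assume that $G=G[\bar S]$. Until the final proof, we also assume that
\begin{equation}\label{eq:heavy}
g_v\ge K\log(\ell_v/\lambda)\qquad\text{for every }v\in H,
\end{equation}
where $K$ is a sufficiently large absolute constant.

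We use two tools. The first is a special case of Finner's generalised H\"older inequality.

\begin{lemma}[\cite{finner}]\label{lem:finner}
Let $\calE_1,\ldots,\calE_s$ be events, each determined by a specified subset of a finite family of independent random elements. Let $\alpha_1,\ldots,\alpha_s>0$. Suppose that, for each random element, the sum of $\alpha_j$ over the events $\calE_j$ that use it is at most~$1$. Then $\Pr(\bigcap_j\calE_j)\le\prod_j\Pr(\calE_j)^{\alpha_j}$.
\end{lemma}

The second is a version of the standard estimate for stars. For a vertex~$u$, a set $X$ of its neighbours and a time interval~$I$, let $O(u,X,I)$ be the set of $t\in I$ with the following property: there is an arrow from $X$ to $u$ at some time $s\in I$ with $s\le t$, and $u$ has no recovery mark in $[s,t]$. If all of $X$ is infected throughout~$I$, then $u$ is infected at all times in $O(u,X,I)$. We write $|O|$ for the length of a set $O$ of times.

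\begin{lemma}\label{lem:relay}
If $|I|=h\le\frac13$, then $\Pr(|O(u,X,I)|<h/2)\le3\emm^{-\lambda|X|h/4}$.
\end{lemma}
\begin{proof}
Write $O=O(u,X,I)$ and condition on the recovery marks of $u$ in~$I$. If there are $R$ of them, they cut $I$ into $R+1$ pieces. The part of each piece outside $O$ is an initial segment, and the lengths of these segments are dominated by independent exponential variables of rate $\lambda|X|$. Hence $\E\,\emm^{\lambda|X||I\setminus O|/2}\le\E\,2^{R+1}=2\emm^h<3$, and the lemma follows from Markov's inequality.
\end{proof}

\subsection{Lit vertices}

When a hub $v$ is understood, we write $\ell=\ell_v$, $m=m(\ell)$, $h=1/m$ and $b=|L_v|$. Definition~\ref{def:reservoir} gives $g_v\le\lambda^2h^2b$ and $g_v\le(b\log m)/\ell$. Let
\[
\mu_v=\lambda hb/32\qquad\text{and}\qquad\nu(\ell)=7\lambda h\ell+7.
\]
The level of a vertex in a reservoir is the level of that reservoir.

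\begin{definition}
A \emph{state} consists of a set $\xi$ of infected vertices, a set $\Lambda\subseteq S$ of \emph{lit} vertices, and a set $U_v\subseteq L_v\cap\xi$ of \emph{witnesses} for each lit hub~$v$, such that
\begin{enumerate}
\item a non-hub in $S$ is lit if and only if it is infected,
\item $|U_v|\ge\mu_v$ for every lit hub $v$, and
\item each vertex of level $\ell$ is a witness for at most $\nu(\ell)$ hubs.
\end{enumerate}
\end{definition}

The last condition prevents many hubs from relying on the same few vertices. By~\eqref{eq:heavy} we have $\mu_v\ge1$, so $\Lambda\ne\emptyset$ implies $\xi\ne\emptyset$.

There is a state with $\xi=\bar S$ and $\Lambda=S$. Indeed, let each hub $v$ send $\lceil\mu_v\rceil/b\le\lambda h$ units of flow to each vertex of~$L_v$. Each edge carries at most~$1$, and a vertex of level $\ell$ receives at most $\lambda h\ell\le\lfloor\nu(\ell)\rfloor$. An integral flow with the same supplies and capacities gives the sets~$U_v$.

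We now use the marks in $[0,1]$ to update a state. For a hub~$v$, cut $[0,1]$ into consecutive slots $I_1,\ldots,I_m$ of length~$h$, and let $I_{m+1}=\emptyset$. If $v$ is lit, let $X_1$ be the set of vertices in $U_v$ with no recovery mark in~$I_1$. Then, for $i=1,\ldots,m$, let $O_i=O(v,X_i,I_i)$ and
\begin{equation}\label{eq:chain}
X_{i+1}=\{x\in L_v:\ \text{$v$ sends an arrow to $x$ during $O_i$, and $x$ has no recovery mark in $I_i\cup I_{i+1}$}\}.
\end{equation}
By induction, $X_i$ is infected throughout $I_i$, the hub $v$ is infected on~$O_i$, and $X_{m+1}$ is infected at time~$1$. If $v$ is not lit, we only define $O_m=I_m$ and the set $X_{m+1}$ given by~\eqref{eq:chain}.

For a vertex $x$ of level~$\ell$, let $H_x$ be the set of hubs $v$ such that $x\in L_v$ and $v$ sends an arrow to $x$ during~$I_m$. Call $x$ \emph{crowded} if $|H_x|>\nu(\ell)$. A hub $v$ \emph{fails} if one of the following occurs.
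\begin{enumerate}[label=(\Alph*)]
\item For some $i\in[m]$, more than half of $L_v$ has a recovery mark in $I_i\cup I_{i+1}$.
\item The hub is lit, and more than half of $U_v$ has a recovery mark in~$I_1$.
\item Neither (A) nor (B) occurs, but $|O_i|<h/2$ or $|X_{i+1}|<2\mu_v$ for some $i$ for which $O_i$ is defined.
\item At least $\mu_v$ crowded vertices $x$ have $v\in H_x$.
\end{enumerate}
Non-hubs never fail. Let $\calF$ be the set of hubs that fail.

In the new state, $\xi$ is the set infected at time~$1$. A hub $v$ is lit if it does not fail, and it either was lit or is infected throughout~$I_m$. Its witnesses are then the vertices of $X_{m+1}$ that are not crowded. They are infected, there are at least $2\mu_v-\mu_v$ of them, and the third condition on states holds by the definition of crowded. Repeating this update in each unit of time gives a Markov chain $(\sigma_t)$ on states.

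\begin{lemma}\label{lem:fail}
Let $c_2=10^{-4}$. From every state, $\Pr(J\subseteq\calF)\le\prod_{v\in J}\emm^{-c_2g_v}$ for all $J\subseteq H$.
\end{lemma}
\begin{proof}
Let $f_v=4m\,\emm^{-g_v/1792}$. We first show, for each of the four types of failure and every $J\subseteq H$, that all hubs in $J$ have a failure of that type with probability at most $\prod_{v\in J}f_v$.

\textbf{Types (A) and (B).} Since $h\le1/64$, the probability that more than half of $k$ given vertices have a recovery mark in a given interval of length at most $2h$ is at most $2^k(2h)^{k/2}\le h^{k/4}$. So (A) has probability at most $mh^{b/4}$, and (B) has probability at most $h^{\mu_v/4}$. Both events are determined by recovery marks in the reservoir. Apply Lemma~\ref{lem:finner} with exponents $1/\ell_v$ for~(A) and $1/\nu(\ell_v)$ for~(B). The required bounds follow from
\[
\frac{b\log m}{4\ell}\ge\frac{g_v}4
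\qquad\text{and}\qquad
\frac{\mu_v\log m}{4\nu(\ell)}\ge\frac{b\log m}{1792}\min\Big\{\frac1\ell,\lambda h\Big\}\ge\frac{g_v}{1792}.
\]

\textbf{Type (C).} Condition on the recovery marks of all non-hubs. The event (C) for $v$ then depends only on the recovery marks of $v$ and the arrows between $v$ and~$L_v$. These events are therefore conditionally independent.

Suppose that (A) and (B) do not occur at~$v$. If $v$ is lit, then $|X_1|\ge\mu_v/2$. Reveal the slots in order, and in each slot reveal $O_i$ before the arrows that leave~$v$. If $|X_i|\ge\mu_v/2$, then Lemma~\ref{lem:relay} shows that $|O_i|<h/2$ with probability at most $3\emm^{-\lambda^2h^2b/256}$. If $|O_i|\ge h/2$, then each of at least $b/2$ vertices joins $X_{i+1}$ independently with probability at least $1-\emm^{-\lambda h/2}\ge\lambda h/4$. In that case, $|X_{i+1}|<2\mu_v$ with probability at most $\emm^{-\lambda hb/64}$. Summing over~$i$, the conditional probability of (C) is at most $4m\,\emm^{-g_v/256}$.

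\textbf{Type (D).} For a vertex $x$ of level~$\ell$, let $Y_x=|H_x\cap J|$ if $x$ is crowded, and let $Y_x=0$ otherwise. These variables are independent, and
\[
\emm^{Y_x}\le1+\sum_{v\in J:\,x\in L_v}\mathbf 1[v\in H_x]\,\emm^{2|H_x|-\nu(\ell)}.
\]
Each of at most $\ell$ hubs belongs to $H_x$ independently with probability at most $\lambda h$. So each term of the sum has expectation at most
\[
\lambda h\exp\big(2+(\emm^2-1)\lambda h\ell-\nu(\ell)\big)\le\lambda h\,\emm^{-5}\le\lambda h/64.
\]
It follows that $\E\exp(\sum_xY_x)\le\exp(\sum_{v\in J}\mu_v/2)$. If (D) occurs at every hub in~$J$, then $\sum_xY_x\ge\sum_{v\in J}\mu_v$. By Markov's inequality, this has probability at most $\prod_{v\in J}\emm^{-\mu_v/2}\le\prod_{v\in J}\emm^{-g_v/64}$.

To combine the four bounds, take a union bound over the assignments of a type to each hub in~$J$. The probability of an intersection of four events is at most the geometric mean of their probabilities, so $\Pr(J\subseteq\calF)\le\prod_{v\in J}4f_v^{1/4}$. Since $m\le128\ell$, the assumption~\eqref{eq:heavy} gives $4f_v^{1/4}\le\emm^{-c_2g_v}$ when $K$ is large.
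\end{proof}

\subsection{Transmission along a tour}

Fix a rooted spanning tree of $G[S]$ and order the children of each vertex. The \emph{tour} of a vertex $u$ is the sequence consisting of~$u$, then the tours of its children in order, then $u$ again. Let $v_1,\ldots,v_N$ be the tour of the root, so that $N=2|S|$ and every vertex of $S$ appears twice. Two consecutive entries are either equal, or a parent and its child, or two siblings. For a state~$\sigma$, let $A(\sigma)=\{i\in[N]:v_i\text{ is lit}\}$.

Fix a state $\sigma$ and let $A=A(\sigma)$. A \emph{link} is a pair $(i,i')$ with $|i-i'|=1$, $i\in A$ and $i'\in[N]\setminus A$. Its \emph{endpoints} are its \emph{tail} $v_i$ and its \emph{head} $v_{i'}$. Every vertex is an endpoint of at most four links. Let $a=\lambda^3/(2\cdot10^6)$.

\begin{lemma}\label{lem:links}
For every set $P$ of links, there is an event $\calE(P)$ of probability at least $1-\emm^{-a|P|}$ with the following property. If $\calE(P)$ occurs and no endpoint of a link in $P$ fails, then the head of some link in $P$ is lit at time~$1$.
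\end{lemma}
\begin{proof}
Call a vertex \emph{quiet} if it has no recovery mark in $[0,1]$, which has probability $1/\emm$. A quiet tail that does not fail is infected throughout $[\frac13,1]$; for a hub, this is because $O_1\ne\emptyset$. A quiet head that does not fail becomes lit if it is infected at some time in $[\frac13,\frac23]$.

The \emph{family} of $u\in S$ consists of $u$ and its children. The two endpoints of a link lie in a unique common family, to which we assign the link. Suppose that $j\ge1$ links of $P$ are assigned to the family of~$u$. We define an event with the stated property, depending only on marks within the family, whose complement has probability at most $\exp(-\lambda^3j/10^6)$.

\textbf{Case 1: $j<1000/\lambda$.} Choose one link. Its tail and head are joined in the tree by a path with one or two edges. Require that the vertices of the path are quiet, that the first edge has an arrow towards the head in $[\frac13,\frac12]$, and that the second edge, if present, has one in $[\frac12,\frac23]$. This has probability at least $\emm^{-3}(\lambda/7)^2\ge\lambda^2/1000$, and $1-\lambda^2/1000\le\exp(-\lambda^3j/10^6)$.

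\textbf{Case 2: $j\ge1000/\lambda$.} Each vertex of the family is an endpoint of at most two of the $j$ links. So the children of $u$ include a set of at least $j/4$ tails and a set of at least $j/4$ heads. These sets are disjoint, since tails are lit and heads are not. Let $X$ be the set of those tails that are quiet, and let $O=O(u,X,[\frac13,\frac23])$. Require that some quiet head in the second set receives an arrow from $u$ during~$O$.

We have $|X|\ge j/22$ except with probability $\emm^{-j/88}$. Given this, Lemma~\ref{lem:relay} shows that $|O|\ge\frac16$ except with probability $3\emm^{-\lambda j/264}$. Given both, each head is quiet and receives such an arrow with probability at least $\lambda/20$, independently of the others. So the event has probability at least $1-5\emm^{-\lambda j/264}\ge1-\emm^{-\lambda j/1000}$.

Finally, choose a parity so that at least $|P|/2$ links are assigned to families of vertices whose depth has that parity. These families are disjoint, so their events are independent. Let $\calE(P)$ be their union.
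\end{proof}

We compare the lit vertices with the line process that has parameters
\[
p=a/24,\qquad q_i=\begin{cases}\emm^{-c_2g_{v_i}/6}&\text{if $v_i$ is a hub,}\\ 1-p&\text{otherwise.}\end{cases}
\]
By~\eqref{eq:heavy}, every hub satisfies $\emm^{-c_2g_v}\le\phi:=\lambda^{c_2K}$. We take $K$ so large that $\sqrt\phi\le a/16$, which also ensures that $q_i\le1-p$. We only compare the probabilities of avoiding a given set. This is weaker than stochastic domination, and it allows us to combine dependent events by taking geometric means.

\begin{lemma}\label{lem:onestep}
For every state $\sigma$ and every $B\subseteq[N]$,
\[
\Pr\big(A(\sigma_1)\cap B=\emptyset\mid\sigma_0=\sigma\big)\le\Pr\big(\eta_1\cap B=\emptyset\mid\eta_0=A(\sigma)\big).
\]
\end{lemma}
\begin{proof}
Let $A=A(\sigma)$, let $P$ be the set of links $(i,i')$ with $i'\in B$, and let $k=|P|$. The line process avoids $B$ if it empties every site of $A\cap B$ and makes no move along a link in~$P$. So the right-hand side is at least $(1-p)^k\prod_{i\in A\cap B}q_i$. We bound the left-hand side, which we call~$\pi$, in three ways.

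If $A(\sigma_1)$ avoids~$B$, then for each $i\in A\cap B$ the vertex $v_i$ is either a hub that fails or a non-hub that is not quiet. Each vertex appears twice in the tour, so Lemma~\ref{lem:fail} and the independence of recovery marks give
\begin{equation}\label{eq:twobounds}
\pi\le\prod_{i\in A\cap B,\ v_i\in H}q_i^3
\qquad\text{and}\qquad
\pi\le\prod_{i\in A\cap B,\ v_i\notin H}(1-1/\emm)^{1/2}\le\prod_{i\in A\cap B,\ v_i\notin H}q_i^3.
\end{equation}

For the third bound, let $Q$ be the set of endpoints of links in~$P$, so that $|Q|\le2k$. For $F\subseteq Q$, let $P_F$ be the set of links in $P$ with no endpoint in~$F$, so that $|P_F|\ge k-4|F|$. If $\calF\cap Q=F$ and $A(\sigma_1)$ avoids~$B$, then $\calE(P_F)$ does not occur. By Lemmas~\ref{lem:fail} and~\ref{lem:links},
\begin{align*}
\pi&\le\sum_{F\subseteq Q}\min\big\{\phi^{|F|},\ \emm^{-a(k-4|F|)}\big\}
\le\sum_{F\subseteq Q}\phi^{|F|/2}\emm^{-a(k-4|F|)/2}\\
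&\le\emm^{-ak/2}\big(1+\emm^{2a}\sqrt\phi\big)^{2k}\le\emm^{-ak/4}\le(1-p)^{3k}.
\end{align*}
The lemma follows by taking the geometric mean of this bound and the two bounds in~\eqref{eq:twobounds}.
\end{proof}

We can now complete the proof.

\reservoirlem*
\begin{proof}
Suppose first that~\eqref{eq:heavy} holds. Let $\psi_t(A)=\Pr(\eta_t=\emptyset\mid\eta_0=A)$. In the percolation representation of the line process, let $D_t$ be the random set of sites from which an open path survives for $t$ steps, with $D_0=[N]$. Then $\psi_t(A)=\Pr(A\cap D_t=\emptyset)$.

We claim that $\Pr(A(\sigma_t)=\emptyset\mid\sigma_0=\sigma)\le\psi_t(A(\sigma))$ for every state~$\sigma$. This is an equality for $t=0$. If it holds for~$t$, then the Markov property and Lemma~\ref{lem:onestep} give
\begin{align*}
\Pr(A(\sigma_{t+1})=\emptyset\mid\sigma_0=\sigma)
&\le\sum_{B\subseteq[N]}\Pr(D_t=B)\Pr(A(\sigma_1)\cap B=\emptyset\mid\sigma_0=\sigma)\\
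&\le\sum_{B\subseteq[N]}\Pr(D_t=B)\Pr(\eta_1\cap B=\emptyset\mid\eta_0=A(\sigma))=\psi_{t+1}(A(\sigma)).
\end{align*}
Start from a state with $\xi=\bar S$ and $\Lambda=S$. If the infection has died out, then no vertex is lit. Let $c_0=c_2/3$. Since $N=2|S|$ and $p\ge\lambda^{29}$, Lemma~\ref{lem:line} gives
\begin{equation}\label{eq:final}
\Pr(\tau_{\bar S}\le t)\le\psi_t([N])\le t\,\lambda^{-406|S|}\prod_{v\in H}\emm^{-c_0g_v}.
\end{equation}

For a general reservoir system, discard the hubs that violate~\eqref{eq:heavy}, together with their reservoirs. What remains is a reservoir system to which~\eqref{eq:final} applies. Each discarded hub satisfies $1\le(\ell_v/\lambda)^{c_0K}\emm^{-c_0g_v}$, so the lemma holds with $C_0=406+c_0K$.
\end{proof}

\end{document}
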